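# Every infinitesimal group scheme is the fundamental group scheme of a smooth Fano variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over an algebraically closed field of any characteristic $p>0$, every finite connected group scheme is the Nori fundamental group scheme of a smooth Fano variety of Picard number one. We deduce exactly which group schemes of $p$-power order occur as $\mathrm{Pic}^\tau$ of a smooth Fano variety. In every positive characteristic we obtain smooth Fano varieties that have torsion line bundles, have arbitrary irregularity, and are not separably uniruled. We also show that the fundamental group scheme of a smooth Fano variety can be infinite.

## 1. Introduction

Throughout, $k$ is algebraically closed of characteristic $p>0$. A *Fano variety* is a smooth connected projective variety with ample anticanonical bundle.

In characteristic zero, a Fano variety is simply connected, has torsion-free Picard group, and has $H^i(\mathcal O)=0$ for $i>0$. In characteristic $p$, its étale fundamental group is finite of order prime to $p$ [CL, Prop. 8.5]. This says nothing about torsors under infinitesimal (finite connected) group schemes, which govern $H^1(\mathcal O)$ and the $p$-torsion of the Picard group. We ask which infinitesimal group schemes occur as Nori's fundamental group scheme $\pi^N(X)$ of a Fano variety $X$.

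### Previous results

* Smooth projective separably rationally connected varieties have trivial $\pi^N$ and $H^1(\mathcal O)=0$ [BdS, Gou].
* Fano varieties of dimension at most three have $H^{>0}(\mathcal O)=0$ and no $p$-torsion line bundles [SB, KT].
* Tanaka [Tan] found klt del Pezzo surfaces with $p$-torsion line bundles over imperfect fields of characteristic 2 and 3. See [BT, FS] for further results in the non-smooth case.
* Totaro [Tot] found Fano varieties violating Kodaira vanishing in every characteristic. They are rational and have Picard number two.
* Waldron and Witaszek [WW] recently constructed a Fano fourfold in characteristic 2 with $H^1(\mathcal O)\cong k$ and no free rational curve. In that characteristic, this answers the question of whether $H^{>0}(\mathcal O)$ vanishes, and Kollár's question of whether Fano varieties are separably rationally connected.
* Without the Fano condition, every finite group scheme is $\pi^N$ of a smooth projective variety [FG].

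To my knowledge, both questions treated in [WW] were open in every odd characteristic. I also know of no earlier statement, in any characteristic, that a Fano variety can have a nontrivial torsion line bundle.

### New results

All our examples have the following property.

> **(∗)** $X$ has Picard number one, and $\Omega^1_X$ contains an ample invertible subsheaf. It has no free rational curve, so it is not separably uniruled. Moreover $H^1(X,L^{-1})\ne0$ for some ample $L$, and $X$ does not lift to $W_2(k)$.

**Theorem A.** *Let $G$ be a finite connected group scheme over $k$, not necessarily commutative. For every sufficiently large $n$, there is a Fano $n$-fold $X$ satisfying (∗) with $\pi^N(X)\cong G$.*

**Corollary B.** *A finite commutative group scheme of $p$-power order is isomorphic to $\mathrm{Pic}^\tau_X$ for some Fano variety $X$ if and only if it is unipotent. In particular, every finite abelian $p$-group is the torsion subgroup of the Picard group of a Fano variety.*

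The simplest examples have dimension linear in $p$.

**Theorem C.** *Let $h\ge0$ and $n\ge(h+1)(2p-1)+p-1$. There is a Fano $n$-fold $X$ satisfying (∗) with*
$$h^1(X,\mathcal O_X)=h,\qquad \operatorname{Pic}X\cong\mathbb Z\oplus(\mathbb Z/p)^{n+2}.$$
*If $h=0$, its only nonzero higher cohomology group of $\mathcal O_X$ is $H^3(X,\mathcal O_X)\cong k$. In that case $\chi(\mathcal O_X)=0$, and $X$ does not lift to characteristic zero.*

Thus $p$-torsion occurs from dimension $3p-2$ on, which is optimal for $p=2$. Irregularity occurs from dimension $5p-3$ on.

**Theorem D.** *For every $p$ and every sufficiently large $n$, there is a Fano $n$-fold satisfying (∗) whose fundamental group scheme is not finite.*

Theorem D contradicts the finiteness of $\pi^N$ for Fano varieties asserted in [AB]. We do not use that paper. We do not decide whether the *étale* fundamental group of a Fano variety can be nontrivial.

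### The method

Tanaka [Tan] starts from a regular curve $C$ and a class in $H^1(C,\mathcal O(-P))$ that dies on a purely inseparable cover of $C$ by a projective line. The cover supplies the positivity for a log Fano surface, while torsion line bundles survive downstairs as descent data.

We reverse this idea and start from the cover. It will be a possibly singular Fano complete intersection $Z$, and $Z\to X$ will kill a class in $H^1(X,\mathcal O(-d))$. The required descent data are stored in a fixed number of variables. Adding many more variables makes the quotient Fano without enlarging the dimension of its bad locus. We then cut away the bad locus as in the Godeaux–Serre construction [Ser].

For $p=2$, the action in Section 3 is the vector field $\sum x_i^2\,\partial/\partial x_i$ used in [WW]. The argument excluding free curves also appears there, and its principle goes back to Kollár [Kol, V.5].

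### Two standard results

**(G)** [SGA2, X 3.4 and XI 3.13] Let $\Lambda$ be a Noetherian local complete intersection ring. If $\dim\Lambda\ge3$, every finite étale cover of its punctured spectrum extends to one of $\operatorname{Spec}\Lambda$. If $\dim\Lambda\ge4$, every line bundle on its punctured spectrum is trivial.

**(N)** [Nor] A vector bundle on a smooth connected projective variety $X$ is *essentially finite* if it is associated with a torsor under a finite group scheme and a representation of that group. These bundles form a Tannakian category whose group is $\pi^N(X)$.

Binomial coefficients are taken modulo $p$ and evaluated by Lucas's theorem.

## 2. Smooth quotients of complete intersections

Fix $q=p^r$ with $r\ge1$, and an integer $d\ge1$. An *action of weight $d$* on a graded $k$-algebra $R$ is an algebra homomorphism
$$\tau_\varepsilon:R\to R[\varepsilon]/(\varepsilon^q),\qquad \tau_\varepsilon f=\sum_{i<q}\varepsilon^iD_if,$$
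such that $D_0=\mathrm{id}$, $\tau_\varepsilon\tau_{\varepsilon'}=\tau_{\varepsilon+\varepsilon'}$, and $D_iR_j\subset R_{j+id}$. In particular it is an action of $\alpha_q$. Setting $D_i=0$ for $i\ge q$, we have $D_iD_j=\binom{i+j}{i}D_{i+j}$.

Let $R=k[T_1,\dots,T_m]$ have positive weights $w_1,\dots,w_m$ and such an action. Let $A$ be its ring of invariants. Since $A$ contains all $q$-th powers,
$$\pi:P=\operatorname{Proj}R\longrightarrow Y=\operatorname{Proj}A$$
is a finite universal homeomorphism.

Call a nonzero homogeneous $g\in A_+$ *good* if $R[1/g]$ contains

* an invariant unit $u$ of weight $1$, and
* an element $z$ of weight $-d$ with $\tau_\varepsilon z=z+\varepsilon$.

For good $g$,
$$R[1/g]=\bigoplus_{i<q}A[1/g]\,z^i,\qquad A[1/g]=A[1/g]_0[u^{\pm1}].\tag{2.1}$$
Indeed, if $j$ is maximal with $D_jf\neq0$, then $D_jf$ is invariant, and subtracting $z^jD_jf$ from $f$ lowers $j$. So the $z^i$ span. Applying $D_j$ to a relation with highest term $z^j$ shows that they are independent.

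Fix a union $Y^\circ$ of charts $D_+(g)$ with $g$ good, and put $P^\circ=\pi^{-1}Y^\circ$. By (2.1), the regular ring $R[1/g]$ is faithfully flat over both $R[1/g]_0$ and $A[1/g]_0$. Hence $P^\circ$ and $Y^\circ$ are smooth. Also $\mathcal O(1)$ is invertible on both, and $P^\circ\to Y^\circ$ is flat of degree $q$.

Call $e>0$ *admissible* if $A_e$ has no common zero on $Y$ and surjects onto $\mathcal O_Y(e)_y/\mathfrak m_y^2\mathcal O_Y(e)_y$ for every closed point $y\in Y^\circ$.

**Lemma 2.1.** *Suppose that at each point of $P^\circ$ some variable of weight one is nonzero. Put $w=\max w_i$. Then every multiple $e$ of $q\cdot\operatorname{lcm}(w_i)$ with $e\ge(2q-1)w+(q-1)d$ is admissible.*

*Proof.* The invariants $T_i^{e/w_i}$ have no common zero.

Fix $y\in Y^\circ$ and let $\Xi=\pi^{-1}(\operatorname{Spec}\mathcal O_{Y,y}/\mathfrak m_y^2)$. The fibre over $y$ is local of length $q$, so the maximal ideal of $\Xi$ has vanishing $2q$-th power. Choose a variable $T$ of weight one that is nonzero on $\Xi$. Then $\mathcal O(\Xi)$ is spanned by monomials of degree at most $2q-1$ in the $T_i/T^{w_i}$. So $R_j\to\mathcal O_P(j)|_\Xi$ is onto for $j=e-(q-1)d$.

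By (2.1), $D_{q-1}:\pi_*\mathcal O_P(j)\to\mathcal O_Y(e)$ is an $\mathcal O_Y$-linear surjection over $Y^\circ$. It maps $R_j$ into $A_e$, which proves the lemma. ∎

The bound does not depend on the number of variables.

**Proposition 2.2.** *Let $e$ be admissible, let $c>\dim(Y\setminus Y^\circ)$, and assume $n=m-1-c\ge3$. For general $F_1,\dots,F_c\in A_e$, put*
$$X=V(F_1,\dots,F_c)\subset Y,\qquad S=R/(F_1,\dots,F_c),\qquad Z=\operatorname{Proj}S=\pi^{-1}X.$$

1. *$X\subset Y^\circ$ is a smooth connected projective $n$-fold, and $\pi^*\omega_X\cong\mathcal O_Z(-\iota)$, where*
$$\iota=\sum w_i-ce-(q-1)d.$$
*In particular, $X$ is Fano if $\iota>0$.*
2. *$\operatorname{Pic}X=\mathbb Z\,\mathcal O_X(1)\oplus\ker\pi^*$, and $\ker\pi^*$ is killed by $q$.*
3. *A vector bundle $E$ on $X$ is essentially finite if and only if $\pi^*E$ is trivial.*
4. *$X$ satisfies (∗).*

*Proof.* (1) Since $A_e$ has no base points, $X$ has dimension $n$ and misses $Y\setminus Y^\circ$. At a point of $Y^\circ$, the tuples $(F_i)$ that vanish and have dependent differentials form a subset of codimension $\dim Y+1$. So a general $X$ is smooth.

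The ring $S$ is a complete intersection of dimension $n+1\ge4$. Therefore
$$H^0(Z,\mathcal O(j))=S_j,\qquad H^i(Z,\mathcal O(j))=0\quad(0<i<n,\ j\in\mathbb Z).\tag{2.2}$$
In particular, $Z$ and $X$ are connected.

Over $Y^\circ$, the pairing $(f,f')\mapsto D_{q-1}(ff')$ on $\pi_*\mathcal O_P$ takes values in $\mathcal O_Y((q-1)d)$. It is perfect, because $z^i$ and $z^{q-1-i}$ are dual. Finite duality gives $\omega_{P^\circ/Y^\circ}\cong\mathcal O(-(q-1)d)$. Since $\omega_{P^\circ}\cong\mathcal O(-\sum w_i)$, adjunction gives the formula. Ampleness can be checked after the finite surjection $\pi$.

(2) The punctured cone $Z^*=\operatorname{Spec}S\setminus\{0\}$ is the $\mathbb G_m$-torsor attached to $\mathcal O_Z(1)$. For $L\in\operatorname{Pic}Z$, the graded module $\bigoplus_jH^0(Z,L(j))$ is invertible by (G), hence graded free. So $\operatorname{Pic}Z=\mathbb Z\,\mathcal O_Z(1)$. Since $\mathcal O_Z^q\subset\mathcal O_X$, the iterated absolute Frobenius $\mathrm{Fr}_X^r$ factors through $\pi$. This proves (2).

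(3) If $\pi^*E$ is trivial, so is $\mathrm{Fr}^{r*}E$. The frame bundle of $E$ then reduces to the $r$-th Frobenius kernel of the general linear group, so $E$ is essentially finite.

For the converse, we first show that $Z$ is simply connected. Let $\mathcal A$ be a finite étale $\mathcal O_Z$-algebra. By (G), $B=\bigoplus_jH^0(Z,\mathcal A(j))$ is finite étale over $S$. The finite-dimensional graded algebra $B/S_+B$ is reduced, so it is concentrated in weight zero. Thus $B$ is free on generators of weight zero, and $B_0\cong B/S_+B$ is a product of copies of $k$. So the cover splits.

Since $\pi$ is a universal homeomorphism, $X$ is also simply connected. An essentially finite $E$ therefore comes from a torsor under a finite connected group scheme. Hence $\mathrm{Fr}^{s*}E$ is trivial for some $s$.

Put $Q=p^s$ and $Z'=\operatorname{Proj}R/(F_1^Q,\dots,F_c^Q)$. Raising to the $Q$-th power defines $\varphi:Z'\to Z$, whose restriction to $Z\subset Z'$ is $\mathrm{Fr}_Z^s$. So $\varphi^*\pi^*E$ is trivial on $Z$. The powers of the ideal of $Z$ in $Z'$ have successive quotients that are sums of sheaves $\mathcal O_Z(-je)$. By (2.2), a trivialising frame lifts to $Z'$. The projection formula now gives
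$$\pi^*E\otimes\varphi_*\mathcal O_{Z'}\cong(\varphi_*\mathcal O_{Z'})^{\oplus\operatorname{rk}E}.$$

The monomials with all exponents less than $Q$ form a basis of $R$ over $R^Q$. Those of weight divisible by $Q$ exhibit $\varphi_*\mathcal O_{Z'}$ as a sum of sheaves $\mathcal O_Z(-a)$ with $a\ge0$, one of which is $\mathcal O_Z$. By Krull–Schmidt, $\pi^*E$ is a sum of such sheaves. Its determinant is torsion, so it is trivial.

(4) The Picard number is one by (2).

On overlaps of good charts, the differences $z-z'$ are invariant. They define a class in $H^1(X,\mathcal O_X(-d))$. If it vanished, the $z$'s could be corrected by invariants to give a nonzero section of $\mathcal O_Z(-d)$, contradicting (2.2). So $H^1(X,\mathcal O_X(-d))\neq0$. A smooth projective variety that lifts to $W_2(k)$ has $H^j(L^{-1})=0$ for $L$ ample and $j<\min(p,\dim)$ [DI, Cor. 2.8]. Thus $X$ does not lift.

The local sections $z^q$ of $\mathcal O_X(-qd)$ differ by $q$-th powers of sections of $\mathcal O_X(-d)$. Their derivatives under the canonical connection on $\mathcal O_X(-qd)$ therefore glue to
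$$\eta\in H^0(X,\Omega^1_X(-qd)).$$
Suppose $\eta=0$. Since $X$ is smooth, locally $z^q=\beta^p$ for a section $\beta$ of $\mathcal O_X(-qd/p)$. The sections $z^{q/p}-\beta$ are nonzero by (2.1). Their differences are sections on the reduced scheme $X$ with zero $p$-th power, so they glue. This gives a nonzero section of $\mathcal O_Z(-qd/p)$, again contradicting (2.2).

Thus $\eta$ is an injection $\mathcal O_X(qd)\to\Omega_X^1$. If $X$ had a free rational curve, it would have one, say $f:\mathbb P^1\to X$, through a general point [Kol, II.3]. Then $f^*\eta$ would be a nonzero map from a line bundle of positive degree to $f^*\Omega^1_X$, all of whose summands have degree at most zero. This is impossible. ∎

### Descent data

Put $X^*=\operatorname{Spec}_X\bigoplus_{j\in\mathbb Z}\mathcal O_X(j)$. By (2.1), $Z^*\to X^*$ is an $\alpha_q$-torsor, while $X^*\to X$ is a $\mathbb G_m$-torsor. By flat descent, vector bundles and finite torsors on $X$ correspond to those on $Z^*$ with a compatible grading and action of weight $d$.

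A *cocycle* over $S$ is a square matrix $C(\varepsilon)=1+\sum_{0<i<q}\varepsilon^iC_i$, where $C_i$ has entries in $S_{id}$, such that
$$C(\varepsilon+\varepsilon')=C(\varepsilon)\,\tau_\varepsilon C(\varepsilon').\tag{2.3}$$
We use the same term over any graded algebra with an action of weight $d$. A cocycle over $S$ defines the action $v\mapsto C(\varepsilon)\tau_\varepsilon v$ on column vectors, and hence a bundle $E_C$ on $X$. Since $H^0(Z^*,\mathcal O)=S$ and $S_0=k$, Proposition 2.2(3) gives the following.

**Lemma 2.3.** *The essentially finite bundles on $X$ are exactly the $E_C$. The morphisms $E_C\to E_{C'}$ are the constant matrices $\Phi$ with $\Phi C=C'\Phi$.* ∎

## 3. Proof of Theorem C

Take $q=p$, $d=1$, and $R=k[x_0,\dots,x_{n+1},v_1,\dots,v_h]$ with all weights one. Define
$$\tau_\varepsilon x_i=\frac{x_i}{1+\varepsilon x_i},\qquad \tau_\varepsilon v_a=v_a.$$
Then $\tau_\varepsilon(1/x_i)=1/x_i+\varepsilon$. For $i\neq j$, the element $(x_ix_j(x_i-x_j))^p$ is good, with $z=1/x_i$ and $u=(1/x_j-1/x_i)^{-1}$.

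Let $Y^\circ$ be the union of these charts. Outside $P^\circ$ all nonzero $x_i$ are equal, so $\dim(Y\setminus Y^\circ)=h$.

**The integer $e=2p$ is admissible.** The $2p$-th powers of the variables have no common zero. For the jet condition, work by symmetry on the chart $(i,j)=(0,1)$. Put
$$s=u/x_0,\qquad t=s^p,\qquad \theta_l=u(1/x_l-1/x_0)\quad(l\ge2).$$
Then $x_1/u=1/(s+1)$ and $x_l/u=1/(s+\theta_l)$. So $(s,\theta_l,v_a/u)$ identifies this chart of $P$ with an open subset of $\mathbb A^1\times(\mathbb P^1)^n\times\mathbb A^h$, on which $D_1=u\,\partial/\partial s$. The chart of $Y$ therefore has local coordinates $t$, $\theta_l^{\pm1}$, $v_a/u$.

Let $\sigma=x_0^px_1^p\in A_{2p}$, which does not vanish on the chart. The following are also invariant polynomials of degree $2p$:
$$x_0^{2p},\qquad v_a(x_0x_1)^{p-1}(x_0-x_1),\qquad (x_0x_1x_l)^p\Big(\frac1{x_1}-\frac1{x_0}\Big)^{p-i}\Big(\frac1{x_l}-\frac1{x_0}\Big)^i\quad(0\le i\le p).$$
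Their ratios to $\sigma$ are
$$1+\frac1t,\qquad \frac{v_a}u,\qquad \frac{\theta_l^i}{t+\theta_l^p}.$$
Take $i=1$ where $\theta_l$ is finite, and $i=p-1$ where $\theta_l=\infty$. The differentials of these ratios then span the cotangent space, as required.

Apply Proposition 2.2 with $c=h+1$. We get an $n$-fold $X$ satisfying (∗). It is Fano, because the hypothesis on $n$ says that
$$\iota=n+2+h-2p(h+1)-(p-1)>0.$$

**The Picard group.** Write $D=D_1=-\sum x_i^2\,\partial/\partial x_i$, so that $D^{p-1}x_i=-x_i^p$. Since $q=p$, a rank-one cocycle is determined by its coefficient $C_1=f=\sum\lambda_ix_i+\sum\mu_av_a$. It satisfies $(D+f)^p=0$. By Jacobson's formula this reads
$$0=D^{p-1}f+f^p=\sum(\lambda_i^p-\lambda_i)x_i^p+\sum\mu_a^pv_a^p\quad\text{in }S_p=R_p.$$
So $\lambda_i\in\mathbb F_p$ and $\mu_a=0$. Each such $f$ arises from the cocycle $\prod(1+\varepsilon x_i)^{\lambda_i}$. Lemma 2.3 gives $\ker\pi^*\cong(\mathbb Z/p)^{n+2}$.

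**Cohomology.** By (2.1), $\mathcal O_X$ has the resolution
$$\pi_*\mathcal O_Z\xrightarrow{D}\pi_*\mathcal O_Z(1)\xrightarrow{D^{p-1}}\pi_*\mathcal O_Z(p)\xrightarrow{D}\pi_*\mathcal O_Z(p+1)\xrightarrow{D^{p-1}}\pi_*\mathcal O_Z(2p)\to\cdots.$$
Its terms have no higher cohomology, by (2.2) and Serre duality with $\omega_Z=\mathcal O_Z(-\iota-p+1)$. So $H^*(X,\mathcal O_X)$ is the cohomology of
$$K(S)=(S_0\to S_1\to S_p\to S_{p+1}\to S_{2p}\to\cdots).$$
In particular, $H^1(X,\mathcal O_X)=\ker(D^{p-1}:R_1\to R_p)=\langle v_1,\dots,v_h\rangle$.

Now let $h=0$. The module $xk[x]$ is free over the Hopf algebra $k[D]/(D^p)$, with basis $x^{1+jp}$ for $j\ge0$. The tensor product of a free module with any module is free, so $R_+$ is free. Hence the analogous complex $K(R)$ has cohomology $k$, in degree zero only. Multiplication by $F_1$ gives
$$0\to K(R)[-4]\to K(R)\to K(S)\to0.$$
Thus $K(S)$ has cohomology $k$ in degrees $0$ and $3$, and no other cohomology. A lift of $X$ to characteristic zero would be Fano, which would force $\chi(\mathcal O_X)=1$. ∎

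## 4. A Fano variety from an arbitrary action

From now on $d=q-1$. Let
$$U=k[x_0,\dots,x_{n+1},y],\qquad \operatorname{wt}x_i=1,\quad \operatorname{wt}y=q.$$
Put $y_i=x_{i+1}^q$ for $i\le n$, and $y_{n+1}=y$. The formulas
$$\tau_\varepsilon x_i=x_i+\varepsilon y_i,\qquad \tau_\varepsilon y=y$$
fix every $y_i$ and define an action of weight $d$.

**Proposition 4.1.** *Let $R'$ be a positively graded polynomial ring in $N$ variables with an action of weight $d$. For all sufficiently large $n$, Proposition 2.2 applies to $R=U\otimes R'$, with some $e>2qd$, and gives a Fano $n$-fold.*

*Proof.* The element $\Delta_{ij}=x_iy_j-x_jy_i$ is invariant of weight $q+1$. For $i\ne j$, the element $y_i\Delta_{ij}$ is good, with $z=x_i/y_i$ and $u=\Delta_{ij}/y_i$. Take $Y^\circ$ to be the union of these charts. It is the locus where some $\Delta_{ij}\ne0$. In particular, some $x_i$ is nonzero at each point of $P^\circ$.

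If all $\Delta_{ij}$ vanish, then either all $x_i=0$, or there is a scalar $\lambda$ with $y_i=\lambda x_i$ for all $i$. In the second case, $(\lambda,x_0)$ determines $x_1,\dots,x_{n+1},y$. So this locus has dimension at most $2$ in $\operatorname{Spec}U$, and $\dim(Y\setminus Y^\circ)\le N+1$.

Take $c=N+2$. By Lemma 2.1, choose an admissible $e>2qd$ independent of $n$. Then $X$ has dimension $n$, and $\iota\ge n-ce-(q-1)d$ is positive for large $n$. ∎

### Proof of Theorem D

Choose $q\ge3$, so that $d\ge2$. Apply Proposition 4.1 to $R'=k[v_1,v_2]$, with weights one and trivial action. The matrix
$$\Theta=v_1^{d-2}\begin{pmatrix}v_1v_2&-v_1^2\\ v_2^2&-v_1v_2\end{pmatrix}$$
is invariant, has weight $d$, and satisfies $\Theta^2=0$. So $1+\lambda\varepsilon\Theta$ is a cocycle for every $\lambda\in k^\times$. Let $E_\lambda$ be the corresponding essentially finite bundle.

We have $S_d=R_d$. The coefficients of the monomials in $\lambda\Theta$ include $-\lambda e_{12}$ and $\lambda e_{21}$, where $e_{ij}$ are the matrix units. By Lemma 2.3, an essentially finite subobject of $E_\lambda$ gives a subspace of $k^2$ stable under both. Hence $E_\lambda$ is simple.

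An isomorphism $E_\lambda\cong E_\mu$ conjugates the pair $(\lambda e_{12},\lambda e_{21})$ to $(\mu e_{12},\mu e_{21})$. Taking the trace of the product gives $\lambda^2=\mu^2$. So $\pi^N(X)$ has infinitely many non-isomorphic simple representations, whereas a finite group scheme has only finitely many. ∎

## 5. A space of jets in $G$

Let $G$ be a finite connected group scheme. We construct a ring $R'$ whose spectrum carries an equivariant $G$-torsor.

By the structure theorem over perfect fields [Wat, 14.4],
$$\mathcal O(G)=k[\xi_1,\dots,\xi_\rho]/(\xi_1^{q_1},\dots,\xi_\rho^{q_\rho}),\qquad q_l=p^{r_l}>1.\tag{5.1}$$
If the $q_l$ are unequal, the full scheme of based jets in $G$ is non-reduced. We will select a smooth part of it using a canonical filtration.

The ideal $I_s=\{f:f^{p^s}=0\}$ is a Hopf ideal, since $k$ is perfect. Let $H_s\subset G$ be the subgroup it defines. With $\Delta$ the comultiplication, put
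$$B_s=\mathcal O(G/H_s)=\{f:\Delta f-f\otimes1\in\mathcal O(G)\otimes I_s\}.$$
This subalgebra is stable under left translations. The formula shows that $B_s\subset B_{s+1}$ and $B_{s+1}^p\subset B_s$.

**Lemma 5.1.** *The coordinates in (5.1) can be chosen so that, for every $s\ge0$, the algebra $B_s$ is generated by the elements $\xi_l^{p^{\max(r_l-s,0)}}$.*

*Proof.* Let $\mathfrak m$ be the augmentation ideal of $\mathcal O(G)$. The fibre of $G\to G/H_s$ over the base point is $H_s$, so $B_s\cap\mathfrak m$ generates the ideal $I_s$. Hence $B_s\cap\mathfrak m$ and $I_s$ have the same image in $\mathfrak m/\mathfrak m^2$.

Since $\xi_l\in I_{r_l}$, we can replace $\xi_l$ by an element of $B_{r_l}\cap\mathfrak m$ with the same linear part. The new elements generate $\mathcal O(G)$ and satisfy $\xi_l^{q_l}=0$. By counting dimensions, (5.1) still holds.

The listed elements lie in $B_s$, by the two inclusions above. By (5.1) they generate the ideal $I_s$. Hence
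$$\dim B_s=|G|/|H_s|=\prod_lp^{\min(r_l,s)}.$$
This is also the dimension of the subalgebra they generate. ∎

Fix these coordinates. Choose $q=p^r>1$ divisible by every $q_l$, and put $\delta_l=q/q_l$. For a $k$-algebra $\Lambda$, define
$$M(\Lambda)=\big\{\gamma\in G(\Lambda[t]/(t^q)) : \gamma^*B_s\subset\Lambda[t^{q/p^s}]\ \text{ for }0\le s\le r\big\}.$$
This functor is stable under left multiplication by $G(\Lambda)$. It is also stable under rescaling $t$, and under $t\mapsto t+\varepsilon$ with $\varepsilon^q=0$. The action of $G$ commutes with both substitutions.

By Lemma 5.1, the conditions on $\gamma$ say exactly that
$$\gamma^*\xi_l=\sum_{0\le j<q,\ \delta_l\mid j}a_{l,j}t^j\qquad\text{for all }l.$$
The $q_l$-th power of this sum is $a_{l,0}^{q_l}$. Therefore $M$ is represented by
$$\mathcal O(M)=J/(a_{1,0}^{q_1},\dots,a_{\rho,0}^{q_\rho}),\qquad J=k[a_{l,j}:0\le j<q,\ \delta_l\mid j].$$
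Give $a_{l,j}$ weight $jd$. Translation of $t$ gives an action of weight $d$ on $J$ and on $\mathcal O(M)$:
$$\tau_\varepsilon a_{l,j}=\sum_{\kappa\ge0,\ \delta_l\mid\kappa,\ j+\kappa<q}\binom{j+\kappa}{j}\varepsilon^\kappa a_{l,j+\kappa}.\tag{5.2}$$

Let $W\subset M$ be the locus $\gamma(0)=1$, that is, all $a_{l,0}=0$. It is an affine space whose coordinates have positive weights. The map $\gamma\mapsto(\gamma(0),\gamma(0)^{-1}\gamma)$ is an isomorphism $M\cong G\times W$, compatible with the grading and the $G$-action. Hence
$$R':=\mathcal O(M)^G\cong\mathcal O(W)$$
is a positively graded polynomial ring. It inherits an action of weight $d$ from $\mathcal O(M)$, and $M\to\operatorname{Spec}R'$ is an equivariant $G$-torsor.

## 6. All cocycles become trivial on $M$

The next proposition will show that this torsor accounts for the whole fundamental group scheme.

**Proposition 6.1.** *Let $\widetilde R=U\otimes\mathcal O(M)$.*

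1. *Every invariant element of $\widetilde R_0$ is constant.*
2. *Every cocycle over $\widetilde R$ has the form $g^{-1}\tau_\varepsilon g$, for an invertible matrix $g$ over $\widetilde R_0$.*

Let $i<q$ be a power of $p$, possibly $1$. Call an element $f$ *$i$-closed* if
$$D_jf=0\quad\text{for }0<j<i\text{ and for }j=(p-1)i.$$
We study $i$-closed elements in each tensor factor.

**Lemma 6.2.** *If $0<\mu\le i$, then every $i$-closed element of $U_{\mu d}$ is zero.*

*Proof.* Let $U'=k[x_0,\dots,x_{n+1},Y_0,\dots,Y_{n+1}]$, where the $Y_l$ are independent invariant variables of weight $q$ and $\tau_\varepsilon x_l=x_l+\varepsilon Y_l$. Consider the span of the monomials in which $x_1,\dots,x_{n+1}$ have exponents less than $q$. It is stable under the action, and $Y_l\mapsto y_l$ maps it isomorphically onto $U$. So it suffices to prove the lemma for $U'$.

The operator $D_j$ has bidegree $(-j,j)$ in $(x,Y)$. We may therefore assume that the $i$-closed element $f$ has bidegree $(a,b)$. From $a+qb=\mu(q-1)$ we get
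$$b<\mu\le i,\qquad a\equiv-\mu\pmod q.$$

Invert $Y_0$, and put $z=x_0/Y_0$ and $x_l'=x_l-zY_l$ for $l\ge1$. The $x_l'$ are invariant, and $\tau_\varepsilon z=z+\varepsilon$. Write $f=\sum_hf_hz^h$, where $f_h\in k[Y,Y_0^{-1},x']$ is homogeneous of degree $a-h$ in $x'$.

Suppose $f_h\neq0$. Then $\binom hj=0$ for $0<j<i$ and for $j=(p-1)i$. This means that $i\mid h$ and $h\not\equiv-i\pmod{pi}$. Since $pi\mid q$,
$$a-h\equiv i-\mu\pmod i,\qquad a-h\not\equiv i-\mu\pmod{pi}.$$
As $a-h\ge0$ and $0\le i-\mu<i$, it follows that $a-h\ge2i-\mu>b$.

Thus $f\in(x_1',\dots,x_{n+1}')^{b+1}$. For any $\alpha\in k^{n+2}$ with $\alpha_0\ne0$, the polynomial $f(\alpha,Y)$ has degree at most $b$ and vanishes to order greater than $b$ at $Y=\alpha$. So it is zero, and hence $f=0$. ∎

**Lemma 6.3.** *Every invariant element of $\mathcal O(M)_0$ is constant. Every $i$-closed $f\in\mathcal O(M)_{id}$ equals $D_ib$ for some $b\in\mathcal O(M)_0$ with $D_jb=0$ for $0<j<i$.*

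*Proof.* The monomials of $J$ in which each $a_{l,0}$ has exponent less than $q_l$ span a stable graded subspace. This subspace maps isomorphically onto $\mathcal O(M)$. So we can lift invariant or $i$-closed elements to $J$ and work there. We use two observations, valid for arbitrary divisors $\delta_l$ of $q$.

*Differentiation.* Fix $l$, and suppose that $j$ is maximal with $\partial f/\partial a_{l,j}\neq0$. If $\kappa>0$, $\delta_l\mid\kappa$ and $j+\kappa<q$, then
$$\frac{\partial(D_\kappa f)}{\partial a_{l,j+\kappa}}=\binom{j+\kappa}{j}\frac{\partial f}{\partial a_{l,j}}.\tag{6.1}$$
To see this, apply the chain rule to $\tau_\varepsilon f$ using (5.2). The variable $a_{l,j'}$ contributes a multiple of $\varepsilon^{j+\kappa-j'}$. Only $j'\le j$ contribute, so only $j'=j$ affects the coefficient of $\varepsilon^\kappa$.

*Replacement.* Suppose that $\delta_l<q$, that $f$ has weight less than $qd$, and that $\partial f/\partial a_{l,j}=0$ for all $j$. Then $f$ lies in the subring generated by the elements $a'_{l,pj}=a_{l,j}^p$ with $pj<q$, together with the variables $a_{l',j}$ with $l'\neq l$. Taking $p$-th powers in (5.2) identifies this subring, with its grading and action, with the ring $J$ for which $\delta_l$ is replaced by $p\delta_l$. Here we use that $\binom{j+\kappa}j=0$ when $j,\kappa<q/p\le j+\kappa$.

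**Invariants.** Let $f$ be invariant of weight zero. If $\delta_l<q$, then (6.1) with $j=0$ and $\kappa=\delta_l$ gives $\partial f/\partial a_{l,0}=0$. Apply replacement repeatedly, until all $\delta_l=q$. In the original variables, $f$ is then a polynomial in the $a_{l,0}^{q_l}$. So it is constant in $\mathcal O(M)$.

**Closed elements.** Let $f$ be $i$-closed of weight $id$, and suppose $\delta=\delta_l<i$. If some $\partial f/\partial a_{l,j}$ is nonzero, take $j$ maximal. Then $j\le i$, by weight. Put
$$\kappa=\begin{cases}i-\delta-j&\text{if }j<i-\delta,\\ (p-1)i&\text{if }j=i-\delta,\\ \delta&\text{if }j=i.\end{cases}$$
In each case $D_\kappa f=0$, $j+\kappa<q$, and $\binom{j+\kappa}j\neq0$. This contradicts (6.1). So replacement applies, and after repeating it we may assume that all $\delta_l\ge i$.

Let $L=\{l:\delta_l=i\}$ and write $a_l=a_{l,0}$. By weight,
$$f=\sum_{l\in L}g_l\,a_{l,i},\qquad g_l\in k[a_1,\dots,a_\rho].$$
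Consider $\omega=\sum_{l\in L}g_l\,da_l$ as a one-form relative to $K=k[a_l:l\notin L]$. The action fixes $K$ modulo $\varepsilon^{pi}$.

Put $s=\varepsilon^i$ and $\gamma_l(s)=\sum_\nu a_{l,\nu i}s^\nu$ for $l\in L$. Then $\tau_\varepsilon a_l=\gamma_l(s)$ and $\tau_\varepsilon a_{l,i}=\gamma_l'(s)$. So the equation $D_{(p-1)i}f=0$ says:
$$\text{the coefficient of }s^{p-1}ds\text{ in }\gamma^*\omega\text{ is zero.}\tag{6.2}$$

We claim that $\omega$ is exact. If $p>2$, specialise to $\gamma(s)=a+\alpha s+\beta s^{p-1}$, with $\alpha,\beta$ vectors of indeterminates. The part of (6.2) linear in $\beta$ is
$$\sum_{l,l'\in L}\frac{\partial g_l}{\partial a_{l'}}(\alpha_l\beta_{l'}-\alpha_{l'}\beta_l)=0.$$
If $p=2$, specialising to $\gamma(s)=a+\alpha s$ gives $\sum(\partial g_l/\partial a_{l'})\alpha_l\alpha_{l'}=0$. In both cases $d\omega=0$.

By the Cartier isomorphism for a polynomial ring over $K$,
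$$\omega=db+\sum_{l\in L}h_la_l^{p-1}da_l,\qquad h_l\in K[a_{l'}^p:l'\in L],$$
for some $b\in k[a_1,\dots,a_\rho]$. For $\gamma(s)=a+\alpha s$, the coefficient in (6.2) is $\sum h_l\alpha_l^p$. So all $h_l=0$ and $\omega=db$. This gives $D_ib=f$. Finally, $D_jb=0$ for $0<j<i$, because all $\delta_l\ge i$. ∎

*Proof of Proposition 6.1.* Since $\widetilde R_0=\mathcal O(M)_0$, part (1) is contained in Lemma 6.3. We prove (2) in three steps.

**Step 1. Every $i$-closed $f\in\widetilde R_{id}$ lies in $\mathcal O(M)$.**

The decomposition $\widetilde R=\mathcal O(M)\oplus(U_+\otimes\mathcal O(M))$ is stable. Suppose the second component of $f$ is nonzero. Write it as $\sum f_\nu\otimes m_\nu$, with $f_\nu\ne0$ and the $m_\nu$ homogeneous and linearly independent.

The operators $D_j$ with $j>0$ raise weights in $\mathcal O(M)$. Hence, if $m_\nu$ has minimal weight, then $f_\nu$ is $i$-closed. Its weight is $\mu d$ with $0<\mu\le i$, because all weights of $\mathcal O(M)$ are multiples of $d$. This contradicts Lemma 6.2.

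**Step 2. Additive cocycles are coboundaries.**

Let $c(\varepsilon)=\sum_{0<j<q}c_j\varepsilon^j$, with $c_j\in\widetilde R_{jd}$, satisfy $c(\varepsilon+\varepsilon')=c(\varepsilon)+\tau_\varepsilon c(\varepsilon')$. We show that $c=\tau_\varepsilon b-b$ for some $b\in\widetilde R_0$. Setting $c_j=0$ for $j\ge q$, the identity reads
$$D_jc_{j'}=\binom{j+j'}{j}c_{j+j'}=D_{j'}c_j\qquad(0<j,j'<q).$$

Let $i$ be minimal with $c_i\neq0$. For $0<j<i$ we get $\binom ijc_i=0$, so $i$ is a power of $p$. We also get $D_jc_i=D_ic_j=0$ for these $j$, and $D_{(p-1)i}c_i=\binom{pi}ic_{pi}=0$. So $c_i$ is $i$-closed.

By Step 1 and Lemma 6.3, subtracting some $\tau_\varepsilon b-b$ makes $c$ vanish modulo $\varepsilon^{i+1}$. Repeating this proves the claim.

**Step 3. Matrix cocycles.**

Give $\widetilde R$ a second grading, called *degree*, by
$$\deg x_l=q^{n+1-l},\qquad\deg y=1,\qquad\deg a_{l,j}=1.$$
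Every $D_j$ preserves degree, and the degree-zero part is $k$.

Let $C$ be a cocycle. Its coefficients $C_j$ have positive weight, so $C-1$ has no terms of degree zero. If $C\ne1$, let $c$ be the component of $C-1$ of lowest degree $\nu\ge1$. By (2.3), its entries are additive cocycles. By Step 2, $c=\tau_\varepsilon b-b$ for a matrix $b$ over $\widetilde R_0$, which we may take homogeneous of degree $\nu$.

The entries of $b$ lie in the nilpotent maximal ideal of $\widetilde R_0\cong\mathcal O(G)$, so $1+b$ is invertible. The cocycle
$$(1+b)\,C\,\tau_\varepsilon(1+b)^{-1}$$
differs from $1$ only in degrees greater than $\nu$. The spaces $\widetilde R_{jd}$ with $j<q$ are finite-dimensional, so this process terminates. We obtain $g$ with $gC\,\tau_\varepsilon(g)^{-1}=1$. ∎

## 7. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* Apply Proposition 4.1 to the ring $R'=\mathcal O(M)^G$ of Section 5. For every large $n$ we get a Fano $n$-fold $X$ satisfying (∗).

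Put $\widetilde S=\widetilde R/(F_1,\dots,F_c)$. As a graded algebra it is $S\otimes\mathcal O(G)$. The $G$-torsor $\operatorname{Spec}\widetilde S\to\operatorname{Spec}S$ is compatible with the grading and the action. Its restriction to $Z^*$ therefore descends to a $G$-torsor
$$\psi:\widetilde X\to X.$$
Since $e>2qd$, the maps $R\to S$ and $\widetilde R\to\widetilde S$ are bijective in weights at most $2qd$. This has two consequences.

First, $H^0(\widetilde X,\mathcal O)$ is the ring of invariants in $\widetilde S_0$, by (2.2). Invariance is tested in weights at most $(q-1)d$. So Proposition 6.1(1) gives
$$H^0(\widetilde X,\mathcal O_{\widetilde X})=k.\tag{7.1}$$

Second, let $E$ be an essentially finite bundle on $X$. By Lemma 2.3, $E\cong E_C$ for a cocycle $C$ over $S$. The identity (2.3) involves only weights at most $(2q-2)d$, so $C$ lifts to a cocycle over $R\subset\widetilde R$. By Proposition 6.1(2), $C=g^{-1}\tau_\varepsilon g$ over $\widetilde R$. The columns of $g^{-1}$ form an invariant frame of weight zero. Hence $\psi^*E$ is trivial.

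Now consider the tensor functor from $\operatorname{Rep}G$ to essentially finite bundles defined by $\psi$. By descent and (7.1), it is fully faithful, and its essential image consists of the bundles trivialised by $\psi$. We have just shown that these are all the essentially finite bundles. So the functor is an equivalence. A $k$-point of $\widetilde X$ identifies the fibre functors, and (N) gives $\pi^N(X)\cong G$. ∎

*Proof of Corollary B.* For a smooth connected projective $X$ and a finite commutative group scheme $\Gamma$ with Cartier dual $\Gamma^\vee$, there are natural isomorphisms
$$\operatorname{Hom}(\Gamma^\vee,\mathrm{Pic}^\tau_X)\cong H^1_{\mathrm{fppf}}(X,\Gamma)\cong\operatorname{Hom}(\pi^N(X),\Gamma).\tag{7.2}$$
See [Mil, III.4.16] and [Nor].

Let $H$ be finite, commutative and unipotent. Then $H^\vee$ is connected, so Theorem A gives $X$ with $\pi^N(X)\cong H^\vee$. The proper group scheme $\mathrm{Pic}^\tau_X$ is finite, since its $k$-points are killed by $q$ by Proposition 2.2(2). By (7.2), Cartier duality and Yoneda's lemma, $\mathrm{Pic}^\tau_X\cong H$.

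Conversely, a finite commutative group scheme of $p$-power order that is not unipotent contains $\mu_p$. If $\mu_p\subset\mathrm{Pic}^\tau_X$, then (7.2) gives a nontrivial étale $\mathbb Z/p$-cover of $X$. This is impossible for a Fano variety, whose étale fundamental group has order prime to $p$ [CL, Prop. 8.5]. ∎
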